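# The Urysohn space is bi-Lipschitz equivalent to C[0,1]

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Urysohn universal metric space $\mathbb U$ is bi-Lipschitz equivalent to the Banach space $C[0,1]$. We also prove that $X\times\mathbb U$ is bi-Lipschitz equivalent to $\mathbb U$ for every complete separable finitely hyperconvex space $X$. It follows that the Gurariĭ space is bi-Lipschitz equivalent to $C[0,1]$. Hence $C[0,1]$ is not determined by its Lipschitz structure or by its uniform structure.

## 1. Introduction

Banach spaces are real. We write $X\approx Y$ if there is a bi-Lipschitz bijection of $X$ onto $Y$.

### Previous results

Ishiki [I] proved that each Urysohn universal *ultrametric* space is isometric to its square. He also proved that this fails for $\mathbb U$, with any $\ell^p$-product metric. This suggests asking which model of $\mathbb U$, and which product theorem, exist in a coarser category.

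In the topological category the answer is known. Uspenskij [U] proved that $\mathbb U$ is homeomorphic to $\ell_2$, and Toruńczyk [T] proved that $\ell_2$ absorbs every complete separable absolute retract as a factor. In the Lipschitz category, Kubiś and Rubin [KR] proved extension theorems for $\mathbb U$. To my knowledge, it was not known whether $\mathbb U$ is even uniformly homeomorphic to some Banach space.

On the Banach space side, $\ell_p$ and $L_p$ for $1<p<\infty$ (see [BL2]) and $c_0$ [GKL] are determined up to linear isomorphism by their Lipschitz structure. Whether this holds for every separable Banach space was a long-standing problem [GLZ]. It was answered negatively in the 2026 preprint [O]; see also [N]. For $C[0,1]$, both the Lipschitz question and the uniform question are listed as open in [GLZ, Table 1], and I know of no later solution. Nothing from [O] or [N] is used here.

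### New results

**Theorem A.** $\mathbb U\approx C[0,1]$.

A nonempty metric space is *finitely hyperconvex* if finitely many closed balls $B(x_i,r_i)$ have a common point whenever $d(x_i,x_j)\le r_i+r_j$ for all $i,j$.

**Theorem B.** If $X$ is complete, separable and finitely hyperconvex, then $X\times\mathbb U\approx\mathbb U$. For the maximum metric on the product, the distortion is at most $3$.

**Corollary C.**

1. $\mathbb U\times\mathbb U\approx\mathbb U$.
2. A separable isometric $L_1$-predual is bi-Lipschitz equivalent to $C[0,1]$ if and only if its dual is nonseparable.
3. The Gurariĭ space and $C[0,1]$ are bi-Lipschitz equivalent but not linearly isomorphic.
4. $C[0,1]$ is bi-Lipschitz equivalent to each of its closed half-spaces.

### Method

We construct a Urysohn metric $\rho$, equivalent to the norm, on a space of continuous functions on the Hilbert cube. Each stage adds one variable and realizes one one-point extension in the sense of Katětov [K]. The new point takes, along the new variable, all values permitted by the Lipschitz condition.

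The difficulty is to keep the distortion bounded. We do this by maintaining an inequality $(H_n)$. To prove it at a given scale, we return to an earlier stage selected by that scale, a device reminiscent of Aharoni's embedding [A].

## 2. Notation

A function $g\ge0$ on a metric space $(Y,\rho)$ is *Katětov* if
$$|g(a)-g(b)|\le\rho(a,b)\le g(a)+g(b)\qquad(a,b\in Y).$$
A Katětov function on a finite set $A\subset Y$ extends to the Katětov function $g(y)=\min_{a\in A}(g(a)+\rho(a,y))$ on $Y$. We say that this extension is *supported on $A$*.

The space $\mathbb U$ is the unique nonempty complete separable metric space in which every Katětov function on a finite subset is realized as $\rho(z,\cdot)$ for some point $z$. As is well known, approximate realization suffices. Indeed, if $z$ realizes $g$ on $A$ with maximal error $\delta$, then $g(z):=\delta$ defines a Katětov extension to $A\cup\{z\}$. Realizing that extension with a much smaller error, and iterating, gives a Cauchy sequence whose limit realizes $g$.

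Fix the constants
$$J=1000,\qquad \Lambda=3\cdot10^{J},\qquad M=100\Lambda,\qquad K=10^5M,\qquad L=400KM.$$

Let $Q_n=[-1,1]^n$ and $V_n=\{y\in C(Q_n):y(0)=0\}$, with the supremum norm. Thus $V_0=\{0\}$. We regard $V_n$ as the subspace of $V_{n+1}$ of functions independent of the last variable.

Let $\Phi_n$ be the set of pairs $\varphi=(\pm,\xi)$ with $\xi\in Q_n$, acting by $\varphi(y)=\pm y(\xi)$. We write $\delta_\xi=(+,\xi)$, and $-\varphi$ for the pair with the opposite sign.

For a real function $f$ on a nonempty set $Y\subset V_n$, put
$$f^\varphi=\inf_{a\in Y}\bigl(\varphi(a)+f(a)\bigr),\qquad e_n[f](y)=\sup_{\varphi\in\Phi_n}\bigl(f^\varphi-\varphi(y)\bigr)\quad(y\in V_n).$$
We use this only when $f-\|\cdot\|$ is bounded below, so these quantities are finite. The following properties are immediate.

* **(E1)** $e_n[f]$ is monotone in $f$, and $e_n[f+c]=e_n[f]+c$. It is 1-Lipschitz for the norm, and $e_n[f]\le f$ on $Y$.
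* **(E2)** $e_n[f]\ge\inf f$. (Take $\varphi=\delta_0$.)
* **(E3)** If $\psi(y)=\sup_{\varphi\in\Phi_n}(c_\varphi-\varphi(y))$ for some constants $c_\varphi$, and $f\ge\psi$ on $Y$, then $e_n[f]\ge\psi$ on $V_n$. This applies to $\psi=\|p-\cdot\|-r$ with $p\in V_n$.

We shall construct compatible metrics $\rho$ on the spaces $V_n$ such that
$$\|x-y\|\le\rho(x,y)\le L\|x-y\| \tag{1}$$
and the following holds.

> **$(H_n)$** Every Katětov function $g$ on $(V_n,\rho)$ satisfies
> $$g(y)\le L\Bigl(e_n[g](y)-\tfrac{11}{12}\inf g\Bigr)\qquad(y\in V_n).$$

Distances to sets are always taken with respect to $\rho$.

## 3. One stage of the construction

Assume that $\rho$ is defined on $V_n$ and satisfies (1) and $(H_n)$. Let $g_n$ be any strictly positive Katětov function on $V_n$ supported on a finite set $A_n$. By (1),
$$g_n^\varphi=\min_{a\in A_n}\bigl(\varphi(a)+g_n(a)\bigr),\qquad -g_n^{-\varphi}\le g_n^\varphi .$$
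Define the continuous function
$$z_n(\xi,\lambda)=\frac{1+\lambda}{2}\,g_n^{\delta_\xi}-\frac{1-\lambda}{2}\,g_n^{-\delta_\xi}\qquad(\xi\in Q_n,\ \lambda\in[-1,1]). \tag{2}$$
Since $z_n(0,\lambda)=\lambda\inf g_n$, we have $z_n\in V_{n+1}\setminus V_n$. Also $\|z_n-y\|\le g_n(y)$ for $y\in V_n$. The extensions of $\varphi\in\Phi_n$ to elements of $\Phi_{n+1}$ take, at $z_n$, all values in the interval
$$I_\varphi=[-g_n^{-\varphi},\,g_n^\varphi].$$

Put $X_n=V_n\cup\{z_n\}$ and $\rho(z_n,\cdot)=g_n$. This gives a metric on $X_n$ that dominates the norm distance.

A *cell* at stage $n$ is a triple $(p,r,f)$, where $p\in X_n$, $r\ge0$, and $f:X_n\to[0,\infty)$ is 1-Lipschitz for $\rho$, such that $f\ge\rho(p,\cdot)-r$ and
$$\rho(p,b)\le Kr+L\,e_n[f|_{V_n}](b)\qquad(b\in V_n). \tag{3}$$
The *cost* of the cell is the function
$$c(y)=Kr+L\,e_{n+1}[f](y)\qquad(y\in V_{n+1}).$$
By (E2) and (E3),
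$$c(y)\ge K\|p-y\|. \tag{4}$$

For every $p\in X_n$, the triple $(p,0,\rho(p,\cdot))$ is a cell, and its cost at $p$ is $0$. Here (3) follows from (1) and (E3) if $p\in V_n$, and from $(H_n)$ if $p=z_n$.

**Lemma 1.** If two cells $(p,r,f)$ and $(p',r',f')$ have costs $c$ and $c'$, then $\rho(p,p')\le c(y)+c'(y)$ for every $y\in V_{n+1}$.

*Proof.* Let $F,F'$ be the restrictions of $f,f'$ to $V_n$. Put
$$u=f(z_n),\qquad u'=f'(z_n),\qquad \Gamma=e_{n+1}[f](y)+e_{n+1}[f'](y).$$
If $\Gamma\ge u+u'$, then $\rho(p,p')\le\rho(p,z_n)+\rho(z_n,p')\le r+r'+\Gamma$, which suffices. So assume $\Gamma<u+u'$.

Fix $\varphi\in\Phi_n$, and put $A=F^\varphi-u$ and $B=u'-F'^{-\varphi}$. Since $F\le u+g_n$ and $F'\le u'+g_n$, we have $A\le\max I_\varphi$ and $B\ge\min I_\varphi$. Given $v\in I_\varphi$, choose an extension $\chi\in\Phi_{n+1}$ of $\varphi$ with $\chi(z_n)=v$. Then
$$\Gamma\ge f^\chi+f'^{-\chi}=u+u'+\min(A,v)-\max(B,v).$$
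If $A>B$, then $A\in I_\varphi$, and the choice $v=A$ contradicts $\Gamma<u+u'$. So $A\le B$, and we may choose $v\in[A,B]\cap I_\varphi$. This gives
$$F^\varphi+F'^{-\varphi}\le\Gamma\qquad(\varphi\in\Phi_n). \tag{5}$$

Put $\tau=\inf F$ and $\tau'=\Gamma-\tau$. Taking $\varphi=\delta_0$ in (5) gives $\tau'\ge\inf F'$. Hence
$$F^\varphi+F^{-\varphi}\le2\tau,\qquad F'^\varphi+F'^{-\varphi}\le2\tau'.$$
Together with (5), these inequalities show that for $\xi\in Q_n$,
$$\max\{F^{\delta_\xi}-\tau,\ F'^{\delta_\xi}-\tau'\}\le\min\{\tau-F^{-\delta_\xi},\ \tau'-F'^{-\delta_\xi}\}.$$
The left side is upper semicontinuous in $\xi$, the right side is lower semicontinuous, and both vanish at $0$. By Hahn's insertion theorem there is a continuous function $b$ between them. Then $b\in V_n$, $e_n[F](b)\le\tau$ and $e_n[F'](b)\le\tau'$. By (3),
$$\rho(p,p')\le\rho(p,b)+\rho(b,p')\le K(r+r')+L\Gamma. \qquad∎$$

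Say that $y\to y'$ is a *slow step of length $\ell$* if $\rho(y,y')\le\ell$ and $\|y-y'\|\le\ell/K$.

**Lemma 2.** The metric $\rho$ extends from $X_n$ to a metric on $V_{n+1}$ that satisfies (1) and has the following properties.

(a) For every cell $(p,r,f)$ with cost $c$, we have $\rho(p,\cdot)\le c$ on $V_{n+1}$.

(b) For $y\in V_{n+1}$, $q\in X_n$ and $\delta>0$, there is a slow step $y\to y'\in X_n$ whose length $\ell$ satisfies
$$\ell+\rho(y',q)\le\rho(y,q)+\delta.$$

(c) If $y_1,y_2\in V_{n+1}$, $\rho(y_1,y_2)<L\|y_1-y_2\|$ and $\delta>0$, there are slow steps $y_i\to y_i'\in X_n$ whose lengths $\ell_i$ satisfy
$$\ell_1+\ell_2+\rho(y_1',y_2')\le\rho(y_1,y_2)+\delta.$$

*Proof.* For $y\in V_{n+1}$ and $a\in X_n$, put
$$k_y(a)=\inf\bigl(\rho(a,p)+c(y)\bigr),$$
the infimum being over all cells. By Lemma 1, $k_y$ is Katětov on $X_n$. By (4) and (E1),
$$k_y(a)\ge\|y-a\|,\qquad |k_y(a)-k_{y'}(a)|\le L\|y-y'\|.$$
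For $a\in X_n$ we have $k_a(a)=0$, so $k_a=\rho(a,\cdot)$.

Let $d(y,y')=\inf_{a\in X_n}(k_y(a)+k_{y'}(a))$. The Katětov inequalities give the triangle inequality for $d$. Moreover, $d$ dominates the norm distance and is $L$-Lipschitz for the norm in each variable. Therefore
$$\rho(y,y'):=\min\{L\|y-y'\|,\ d(y,y')\}$$
is a metric satisfying (1).

For $a\in X_n$ we have $d(y,a)=k_y(a)\le L\|y-a\|$, so $\rho(y,a)=k_y(a)$. Thus the new metric extends the old one, and (a) holds. By (a) and (4), $y\to p$ is a slow step of length $c(y)$ for every cell. Choosing nearly optimal cells in the infima gives (b) and (c). ∎

## 4. Cells persist

In Sections 4–6, assume that $\rho$ has been constructed on $V_0,\dots,V_N$ as in Section 3, and that $(H_n)$ holds for $n<N$. We shall prove $(H_N)$. The next lemma reduces this to an inequality at a single stage of our choice.

**Lemma 3.** Let $g$ be Katětov on $V_N$, with $t=\inf g>0$. Let $m\le N$, and suppose that either $p\in V_m$, or $m<N$ and $p=z_m$. Assume that $r:=g(p)+t\le10Mt$.

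Let $\varepsilon:V_N\to[0,\infty)$ be 1-Lipschitz for the norm, with $\varepsilon\le g-t+t/50$. Put $\kappa=2/K$ and
$$f=\max\bigl\{(1-\kappa)\varepsilon+\kappa(\rho(p,\cdot)+r),\ \ \rho(p,\cdot)-r\bigr\}.$$
Then $f\ge\varepsilon$. If moreover
$$\rho(p,b)\le Kr+L\,e_m[f|_{V_m}](b)\qquad(b\in V_m), \tag{6}$$
then $g$ satisfies the inequality in $(H_N)$.

*Proof.* Since $\varepsilon\le g\le\rho(p,\cdot)+r$, we have $f\ge\varepsilon\ge0$. Also $f$ is 1-Lipschitz for $\rho$.

Suppose that (6) holds with $n$ in place of $m$, where $m\le n<N$. Then $(p,r,f|_{X_n})$ is a cell at stage $n$. Given $y\in V_{n+1}$ and $\delta>0$, take the slow step $y\to y'$ of Lemma 2(b) with $q=p$. Along this step $\varepsilon$ increases by at most $\ell/K$, while $\rho(p,\cdot)$ decreases by at least $\ell-\delta$. So both terms defining $f$ decrease by at least $\ell/K-\delta$, and
$$f(y')+\|y-y'\|\le f(y)+\delta.$$
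It follows that $e_{n+1}[f|_{V_{n+1}}]=e_{n+1}[f|_{X_n}]$. Lemma 2(a) now gives (6) with $n+1$ in place of $m$. By induction, (6) holds with $N$ in place of $m$.

Since $\rho(p,\cdot)\le g-t+r$, we have
$$f\le g-t+t/50+2\kappa r\le g-t+t/40.$$
Also $(K+1)r\le Lt/20$. Hence for $y\in V_N$,
$$g(y)\le r+\rho(p,y)\le L\bigl(e_N[g](y)-t+t/40+t/20\bigr)\le L\bigl(e_N[g](y)-\tfrac{11}{12}t\bigr). \qquad∎$$

## 5. Descent to an earlier stage

Fix $m<N$. For $\varphi=(\pm,\xi)\in\Phi_m$, define
$$\hat\varphi=\bigl(\pm,(\xi,\pm1,\dots,\pm1)\bigr)\in\Phi_N,$$
with the same sign throughout. Then $\hat\varphi=\varphi$ on $V_m$. By (2), for $m\le n<N$,
$$\hat\varphi(z_n)=\hat\varphi(a)+\rho(z_n,a)\quad\text{for some }a\in V_n. \tag{7}$$
Put
$$h=\widehat{\delta_0},\qquad S(y)=\sup_{\varphi\in\Phi_m}\hat\varphi(y).$$
Both functions are 1-Lipschitz for the norm, and $h$ vanishes on $V_m$.

Given $\varphi\in\Phi_m$, $p\in V_m$, $\delta>0$ and $u_0,v_0\in V_N$, we move a pair $(u,v)$ from $(u_0,v_0)$ into $V_m\times V_m$. We use four kinds of move.

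* **$u$-move.** The point $u$ moves to $u'$ with $\hat\varphi(u)-\hat\varphi(u')=\rho(u,u')$. The length of the move is $\rho(u,u')$.
* **$v$-move.** The point $v$ moves to $v'$ with $h(v)-h(v')=\rho(v,v')$. The length of the move is $\rho(v,v')$.
* **Approach.** Both points make slow steps. The length of the move is the sum of their lengths. The distance $\rho(u,v)$ decreases by at least this length, up to an error.
* **Joint move.** Here $u=v$, and both points make the same slow step, whose length is the length of the move. The distance $\rho(v,p)$ decreases by at least this length, up to an error.

A *descent* is a finite sequence of such moves that ends in $V_m\times V_m$ and has total error at most $\delta$.

Descents exist. Suppose $u,v\in V_{n+1}$ with $n\ge m$. If $\rho(u,v)<L\|u-v\|$, Lemma 2(c) gives an approach into $X_n\times X_n$. Otherwise $u\to v$ is a slow step of length $\rho(u,v)$. We make this approach, and then a joint move into $X_n$ by Lemma 2(b). In either case, we then use (7) to move any point located at $z_n$ into $V_n$. Each error can be made arbitrarily small.

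At any moment of a descent, let $\alpha,\beta,\gamma,\eta$ be the total lengths so far of the $u$-moves, $v$-moves, approaches and joint moves, respectively. Put $\omega=(\gamma+\eta)/K$. Summing over the moves gives
$$\hat\varphi(u_0)\ge\hat\varphi(u)+\alpha-\omega,\qquad h(v_0)\ge h(v)+\beta-\omega, \tag{8}$$
$$\|u_0-u\|\le\alpha+\omega,\qquad\|v_0-v\|\le\beta+\omega,\qquad\rho(v_0,v)\le\beta+\gamma+\eta, \tag{9}$$
$$\rho(u,v)\le\rho(u_0,v_0)+\alpha+\beta-\gamma+\delta,\qquad\rho(v,p)\le\rho(v_0,p)+\beta+\gamma-\eta+\delta. \tag{10}$$
These imply
$$\hat\varphi(u_0)-\hat\varphi(v_0)\ \ge\ \alpha-\beta-2\omega-\rho(u,v)\ \ge\ \gamma-2\beta-2\omega-\rho(u_0,v_0)-\delta. \tag{11}$$

Write $h_+=\max(h,0)$.

**Lemma 4.** Let $w\in V_N$ and $R>0$, with $\operatorname{dist}(w,V_m)\le R$. Then $h(w)\ge-7R/K$. Moreover, there is $p\in V_m$ with $\rho(w,p)\le2R$ such that
$$\rho(p,b)\le L\bigl(S(w-b)-\tfrac12h_+(w)+84R/K\bigr)\qquad(b\in V_m).$$

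*Proof.* Put $D=\operatorname{dist}(w,V_m)$, $H=h_+(w)$, $\delta=R/K$ and $\sigma=7R/K$. Note that $H\le D\le R$. Choose $p\in V_m$ with $\rho(w,p)\le D+\delta$.

Fix $\varphi\in\Phi_m$ and consider the end of a descent from $(w,w)$. By (11), (8) and (10),
$$\gamma\le2\beta+2\omega+\delta,\qquad\beta\le h(w)+\omega,\qquad\eta\le D+\beta+\gamma+2\delta.$$
Thus $K\omega=\gamma+\eta\le6R+9\omega+4\delta$, and so $\omega\le\sigma$. In particular $h(w)\ge\beta-\omega\ge-\sigma$.

By (9), $D\le\beta+\gamma+\eta$. Hence the second inequality in (10) gives $\rho(v,p)\le2\beta+2\gamma+2\delta$. Adding the first inequality in (10), we get
$$\rho(u,p)\le\alpha+3\beta+\gamma+3\delta\le\alpha+5H+11\sigma.$$
Since $h(u)=0$, (9) also gives $H\le\alpha+\sigma$.

Let $G=\max\{\rho(p,\cdot),6H\}$ on $V_m$. This is a Katětov function with infimum $6H$, and it does not depend on $\varphi$. The last two estimates give $\alpha\ge G(u)-5H-11\sigma$. By (8),
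$$\hat\varphi(w)\ge G^\varphi-5H-12\sigma.$$
As $\varphi$ was arbitrary, $e_m[G](b)\le S(w-b)+5H+12\sigma$. Now $(H_m)$ yields
$$\rho(p,b)\le G(b)\le L\bigl(e_m[G](b)-\tfrac{11}{2}H\bigr)\le L\bigl(S(w-b)-\tfrac12H+12\sigma\bigr). \qquad∎$$

**Lemma 5.** Let $g$ be Katětov on $V_N$, with $t=\inf g>0$ and $\Lambda t\le\inf_{V_m}g\le Mt$. Then there is $w\in V_N$ with $g(w)\le\Lambda t$ such that
$$S(w-y)\le g(y)-t+\tfrac12h_+(w)+t/100\qquad(y\in V_N).$$

*Proof.* If some $w$ has $g(w)\le2t$ and $h(w)\ge6t$, it works, because $S(w-y)\le\rho(w,y)\le g(y)+2t$. Assume there is no such $w$.

Every $v\in V_N$ satisfies $\operatorname{dist}(v,V_m)\le g(v)+Mt$. So Lemma 4 gives
$$h(v)\ge-7\bigl(g(v)+Mt\bigr)/K. \tag{12}$$
For $0\le i\le J$, put $\mu_i=\inf\{h(v):g(v)\le2\cdot10^it\}$. Then
$$6t>\mu_0\ge\mu_1\ge\dots\ge\mu_J\ge-t.$$
Hence $\mu_i<\mu_{i+1}+7t/J$ for some $i<J$. Put $d=2\cdot10^it$, so that $d\ge 2t$ and $10d<\Lambda t$. Choose $w$ with
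$$g(w)\le d,\qquad h(w)<\mu_{i+1}+7t/J\le7t.$$

Fix $y\in V_N$ and $\varphi\in\Phi_m$. Take a descent from $(u_0,v_0)=(y,w)$, with $p=0$ and $\delta=t/10$.

*Claim.* At any moment when $\eta=0$ and $\gamma\le3d$, we have $\omega\le t/(2J)$, $\beta\le8t/J$ and $v\notin V_m$.

Indeed, $\omega\le3d/K\le t/(2J)$. By (9), $g(v)\le4d+\beta$. By (8) and (12),
$$\beta\le7t+7(4d+\beta+Mt)/K+\omega.$$
Therefore $\beta\le8t$, and $g(v)\le10d<\Lambda t$. This shows that $v\notin V_m$ and $h(v)\ge\mu_{i+1}$. Applying (8) again gives $\beta\le7t/J+\omega$, which proves the claim.

The descent ends with $v\in V_m$, and no joint move occurs before $u=v$. So there is a first moment at which $u=v$ or $\gamma>3d$. At that moment $\eta=0$ and $\beta\le8t/J$. (If $\gamma>3d$, apply the claim just before the last move. That move was an approach and did not change $\beta$.)

If $\gamma\le3d$ at this moment, then $u=v$, and the first inequality in (11) gives
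$$\hat\varphi(w-y)\le\beta+2\omega\le9t/J<t/100.$$
If $\gamma>3d$, the second inequality in (11) gives
$$\hat\varphi(w-y)\le-(1-2/K)\gamma+2\beta+g(y)+d+\delta\le g(y)-t.$$
In both cases $\hat\varphi(w-y)\le g(y)-t+t/100$. Take the supremum over $\varphi$. ∎

## 6. Proof of Theorem A

**Proposition 6.** $(H_N)$ holds.

*Proof.* Let $g$ be Katětov on $V_N$ and put $t=\inf g$. For any $a\in V_N$, (E3) and (1) give
$$e_N[g](y)\ge\|a-y\|-g(a)\ge\frac{g(y)-g(a)}{L}-g(a).$$
This settles the case $t=0$. Assume $t>0$. We apply Lemma 3, and use its notation $r$ and $f$.

If $g(0)<\Lambda t$, take $m=0$, $p=0$ and $\varepsilon=0$. Then (6) is trivial. This includes the case $N=0$.

Otherwise, let $m<N$ be the largest index with $\inf_{V_m}g\ge\Lambda t$. There are three cases.

*Case 1: $\inf_{V_m}g\le Mt$.* Take $w$ from Lemma 5. Then take $p$ from Lemma 4, with $R=2Mt$. We have $r\le\Lambda t+4Mt+t\le10Mt$. Define
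$$\psi(y)=S(w-y)-\tfrac12h_+(w)+168Mt/K,\qquad\varepsilon=\max(\psi,0).$$
The function $\varepsilon$ is 1-Lipschitz for the norm, and Lemma 5 gives $\varepsilon\le g-t+t/50$. On $V_m$, the function $\psi$ has the form required in (E3), and $f\ge\varepsilon\ge\psi$. By (E3) and Lemma 4,
$$L\,e_m[f|_{V_m}]\ge L\psi\ge\rho(p,\cdot)\quad\text{on }V_m.$$
So (6) holds.

*Case 2: $\inf_{V_m}g>Mt$ and $g(z_m)\le10\Lambda t$.* Take $p=z_m$ and $\varepsilon=0$. Then $r\le11\Lambda t$, and
$$\inf g_m=\operatorname{dist}(z_m,V_m)\ge90\Lambda t\ge2r.$$
On $V_m$ we have $f\ge g_m-r$. By $(H_m)$,
$$L\,e_m[f|_{V_m}]\ge L\bigl(e_m[g_m]-r\bigr)\ge g_m=\rho(p,\cdot).$$
So (6) holds.

*Case 3: $\inf_{V_m}g>Mt$ and $g(z_m)>10\Lambda t$.* By maximality of $m$, there is $p\in V_{m+1}$ with $g(p)<\Lambda t$. Then $r\le2\Lambda t$, and $\operatorname{dist}(p,X_m)\ge9\Lambda t\ge2r$. We apply Lemma 3 at stage $m+1$, with $\varepsilon=0$. By (1) and (E3), it suffices to show that $f(a)\ge\|p-a\|$ for every $a\in V_{m+1}$.

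If $\rho(p,a)=L\|p-a\|$, this follows from $f(a)\ge\kappa\rho(p,a)$. Otherwise apply Lemma 2(c) to $p$ and $a$. The step from $p$ ends in $X_m$, so its length satisfies $\ell_1\ge2r$. Hence
$$\|p-a\|\le\frac{\ell_1+\ell_2}{K}+\rho(p',a')\le\rho(p,a)-r+\delta\le f(a)+\delta.$$
Let $\delta\to0$. ∎

Thus the construction continues through all stages, for any choice of the functions $g_n$.

For each $k$, fix a countable dense subset of $V_k$. For each finite subset $A$ of it, fix a countable dense family of strictly positive Katětov functions on $A$. These data are available once $\rho$ is defined on $V_k$. By the usual bookkeeping, we arrange that each of these functions is used to define $g_n$ at some stage $n\ge k$. It is then realized by $z_n$.

The union of the spaces $V_n$ is dense in
$$V=\{y\in C([-1,1]^{\mathbb N}):y(0)=0\}.$$
By (1), $\rho$ extends to a complete separable metric on $V$ that still satisfies (1). Every Katětov function on a finite subset of $V$ is approximately realized. To see this, extend it to $V$, add a small positive constant, and restrict it to nearby points of one of the chosen dense sets. Hence $(V,\rho)$ is isometric to $\mathbb U$, and $\mathbb U\approx(V,\|\cdot\|)$.

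By Milutin's theorem, $C(Q)$ is linearly isomorphic to $C[0,1]$ for every uncountable compact metric space $Q$. Also, $C[0,1]$ is isomorphic to its closed hyperplanes (see [AK, Chapter 4] for both facts). So $V$ is isomorphic to $C[0,1]$. This proves Theorem A. ∎

## 7. Products and consequences

*Proof of Theorem B.* On $X\times\mathbb U$, put
$$d_0=\max(d_X,d_{\mathbb U}),\qquad d_1=d_X+2d_{\mathbb U}.$$
Then $d_0\le d_1\le3d_0$. Suppose that a nonempty finite subset $B$ carries a metric $\rho$ with $d_0\le\rho\le d_1$. We can extend it in two ways while keeping these inequalities.

First, we can add any prescribed point $w$, by setting
$$\rho(w,b)=\min_{a\in B}\bigl(d_1(w,a)+\rho(a,b)\bigr).$$

Second, we can realize any strictly positive Katětov function $g$ on $(B,\rho)$. Write $b=(b_1,b_2)$. By finite hyperconvexity, there is $x\in X$ with $d_X(x,b_1)\le g(b)$ for all $b\in B$. By the extension property of $\mathbb U$, there is $u\in\mathbb U$ with
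$$d_{\mathbb U}(u,b_2)=\min_{a\in B}\bigl(g(a)+d_{\mathbb U}(a_2,b_2)\bigr)\qquad(b\in B).$$
Put $w=(x,u)$. Then $d_0(w,b)\le g(b)$. If $a$ attains the minimum for $b$, then
$$d_1(w,b)\ge d_X(a_1,b_1)-g(a)+2g(a)+2d_{\mathbb U}(a_2,b_2)\ge g(a)+\rho(a,b)\ge g(b).$$
So $w\notin B$, and we may set $\rho(w,\cdot)=g$.

Alternate the two extensions. Use the first to include a countable dense set. Use the second to realize a countable dense family of Katětov functions on every finite set obtained. The resulting metric extends to $X\times\mathbb U$ and lies between $d_0$ and $d_1$. It is complete and separable, and it approximately realizes every Katětov function on a finite set. Hence it is isometric to the metric of $\mathbb U$. ∎

*Proof of Corollary C.*

(1) The space $\mathbb U$ is finitely hyperconvex. Indeed, if $d(x_i,x_j)\le r_i+r_j$ for all $i,j$, then $\min_i(r_i+d(x_i,\cdot))$ is Katětov, and a point realizing it on $\{x_i\}$ lies in every ball. Apply Theorem B.

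(2) Let $E$ be a separable $L_1$-predual. By Lindenstrauss [L], every real $L_1$-predual is finitely hyperconvex. Theorems A and B therefore give $E\oplus C[0,1]\approx C[0,1]$.

If $E^*$ is nonseparable, then by Lazar and Lindenstrauss [LL], $E$ contains a complemented copy of $C(\Delta)$, where $\Delta$ is the Cantor set. Since $C(\Delta)$ is isomorphic to its square and to $C[0,1]$, the space $E$ is isomorphic to $E\oplus C[0,1]$. Hence $E\approx C[0,1]$.

Conversely, for separable Banach spaces, separability of the dual (the Asplund property) is preserved by bi-Lipschitz equivalence; see [BL2] and [GLZ, Table 4].

(3) The Gurariĭ space is a separable $L_1$-predual. It contains every separable Banach space, so its dual is nonseparable, and (2) applies. It is not isomorphic to a complemented subspace of any space of continuous functions on a compact space. This follows from [BL1] and a theorem of Wojtaszczyk; see [GK].

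(4) Every closed half-space of $C[0,1]$ is bi-Lipschitz equivalent to $[0,\infty)\times C[0,1]$, and $[0,\infty)$ is finitely hyperconvex. Apply Theorems A and B. ∎

**Remark.** No translation-invariant Urysohn metric on a Banach space is bi-Lipschitz equivalent to the norm, so the lack of invariance in our construction is necessary.

Suppose $\rho$ were such a metric, and let $\lambda=\sup_{v\ne0}\rho(0,v/2)/\rho(0,v)<\infty$. Given $v\ne0$, put $t=\rho(0,v)/2$. Choose $z$ with $\rho(z,\pm v/2)=t$ and $\rho(z,0)=t+\rho(0,v/2)$. Since $z=\frac12(z-\frac v2)+\frac12(z+\frac v2)$, invariance gives $\rho(0,z)\le2\lambda t$. Thus $\rho(0,v/2)\le(\lambda-\frac12)\rho(0,v)$ for every $v$, which contradicts the definition of $\lambda$.
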